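\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[margin=30truemm]{geometry}
\usepackage{hyperref}

\title[K\"ahler metrics on moduli spaces]{On K\"ahler metrics on the moduli space of polarized K\"ahler manifolds with semiample canonical bundle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newtheorem{setup}[thm]{Setup}
\numberwithin{equation}{section}

\newcommand{\db}{\bar\partial}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\sa}{\mathrm{sa}}

\begin{document}

\begin{abstract}
We prove that the moduli space of polarized compact K\"ahler manifolds with semiample canonical bundle is a K\"ahler space. The Kodaira dimension is arbitrary, and the polarization need neither be rational nor contain a metric of constant scalar curvature. This is the transcendental counterpart of Viehweg's quasi-projectivity theorem.

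The K\"ahler potentials come from an explicit norm on the determinant of the space of pluricanonical forms. We show that its curvature is strictly positive in every direction, including the obstructed directions at singular points of the moduli space.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

All complex spaces in this paper are reduced and Hausdorff, and all manifolds are connected.

\subsection{Background on K\"ahler metrics on moduli spaces}

A \emph{polarized K\"ahler manifold} is a pair $(X,\alpha)$ of a compact complex manifold and a K\"ahler class $\alpha\in H^2(X,\mathbb{R})$. Fujiki \cite{Fuj} and Schumacher \cite{Sch84} showed that the non-uniruled ones have a coarse moduli space $\fM$, which is a complex space. We write $\fM^{\sa}\subset\fM$ for the locus where $K_X$ is semiample. This locus is open (Lemma \ref{lem:plurigenera}), and the abundance conjecture predicts that it contains every $(X,\alpha)$ with $K_X$ nef.

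For rational $\alpha$, Viehweg \cite{Vie91,Vie95} proved that manifolds with semiample canonical bundle have quasi-projective moduli. Nothing of this kind holds for transcendental $\alpha$. For instance, K3 surfaces with a very general polarization are parameterized by a bounded symmetric domain. The natural substitute for quasi-projectivity is the K\"ahler property.

\begin{ques}\label{ques:main}
Is $\fM^{\sa}$ a K\"ahler space?
\end{ques}

K\"ahler metrics on parts of $\fM$ have been obtained from canonical metrics on the manifolds themselves. Koiso \cite{Koi} treated K\"ahler--Einstein manifolds (see also \cite{Sch85}). Fujiki--Schumacher \cite{FS} constructed a Weil--Petersson metric on the locus where $\alpha$ contains a constant scalar curvature K\"ahler (cscK) metric, and Dervan--Naumann \cite{DN} took up the case of larger automorphism groups.

The cscK locus does not contain $\fM^{\sa}$, by an example of Ross \cite{Ros}. Jian--Shi--Song \cite{JSS} proved that $c_1(K_X)+\epsilon\alpha$ contains a cscK metric for small $\epsilon>0$, but their bound on $\epsilon$ depends on $(X,\alpha)$. So this route is confined to relatively compact parts of $\fM^{\sa}$, whereas the components of $\fM^{\sa}$ are in general neither compact nor of finite type.

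\subsection{Main result}

We answer Question \ref{ques:main} affirmatively.

\begin{thm}\label{thm:main}
The moduli space $\fM^{\sa}$ of polarized K\"ahler manifolds with semiample canonical bundle is a K\"ahler space.
\end{thm}

The theorem concerns the whole space, and no normalization is taken. The proof uses no cscK metric on $X$ and no boundedness theorem. It does use the semiampleness of $K_X$, and we do not decide whether all of $\fM$ is K\"ahler.

\subsection{The potentials of the metric}

Let $X$ be a compact complex manifold of dimension $n$ and let $m\ge2$. For a tuple $u=(u_1,\dots,u_r)$ of sections of $K_X^{m}$, written locally as $u_i=h_i\,(dz^1\wedge\dots\wedge dz^n)^{m}$, we put
\[
|u|^{2/m}:=\Bigl(\sum_i|h_i|^2\Bigr)^{1/m}d\lambda,\qquad I(u):=\int_X|u|^{2/m},
\]
where $d\lambda$ is the Lebesgue measure of the chart.

\begin{de}\label{de:norm}
Let $r=h^0(X,K_X^m)>0$. For a nonzero $e\in\det H^0(X,K_X^m)$, we set
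\[
\|e\|_m^2:=\inf\bigl\{I(u)^{mr}\bigm| u_1\wedge\dots\wedge u_r=e\bigr\}.
\]
\end{de}

The exponent is chosen so that $\|ce\|_m=|c|\,\|e\|_m$. Theorem \ref{thm:main} is deduced from the following statement on families (see Definition \ref{de:family}).

\begin{thm}\label{thm:precise}
Let $\pi\colon\cX\to S$ be a polarized family over a connected complex space, and suppose that all fibers have semiample canonical bundle. Let $m\ge2$ be such that $h^0(X_s,K_{X_s}^m)>0$ for some $s$. Then the following hold.
\begin{enumerate}
\item The sheaf $\pi_*\omega_{\cX/S}^m$ is locally free and commutes with base change.
\item For every local generator $e$ of $\lambda_m:=\det\pi_*\omega^m_{\cX/S}$, the weight $\Psi:=-\log\|e\|_m^2$ is continuous and plurisubharmonic.
\item Let $0\in S$. If $K_{X_0}^m$ is globally generated and the Kodaira--Spencer map $T_0S\to H^1(X_0,T_{X_0})$ is injective, then $\Psi$ is smooth and strictly plurisubharmonic near $0$.
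\end{enumerate}
\end{thm}

Here $T_0S$ is the Zariski tangent space. If $K^m_{X_s}$ is trivial, then $\Psi=-m\log\int_{X_s}|e|^{2/m}$, which is a multiple of the usual Weil--Petersson potential. The theorem has the following consequence, in which the fibers need not be algebraic.

\begin{cor}\label{cor:compact}
In Theorem \ref{thm:precise}, suppose that $S$ is compact and that the Kodaira--Spencer map is injective at every point. Then $\lambda_m$ is ample for all sufficiently divisible $m$, and $S$ is projective.
\end{cor}

\subsection{Outline of the proof}

The main point is Theorem \ref{thm:precise} (3). Since $\|e\|_m$ is an infimum, any holomorphic frame that is optimal at $0$ gives a lower bound for the Levi form of $\Psi$ at $0$. This bound depends only on a first order deformation of $X_0$. Hence it makes sense for tangent vectors that are not tangent to any disc in $S$. For a suitable frame, we write the bound as a sum of nonnegative terms (Lemma \ref{lem:identity} and Theorem \ref{thm:negative}).

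If all these terms vanish, then the deformation is trivial locally over the base of the Iitaka fibration, and the local trivializations differ by vertical holomorphic vector fields. When the Iitaka fibers are irregular, such a deformation may be nontrivial and yet invisible to pluricanonical forms (Example \ref{ex:bundle}). The polarization rules this out. Over the smooth locus of the fibration, it selects a unique correction of each local trivialization. That correction is an orthogonal projection with respect to the Calabi--Yau measures of the fibers. It is therefore square integrable, and it extends across the singular fibers (Proposition \ref{prop:vertical}).

Finally, we do not assume that a single $m$ works on a whole component of $\fM^{\sa}$. Instead, we add the weights for all $m$ with rapidly decreasing coefficients, and apply a smoothing theorem of Varouchas.

\subsection{Related works}

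The integral $\int|u|^{2/m}$ of a single section goes back to Narasimhan--Simha \cite{NS}. The minimizing bases in Definition \ref{de:norm} are, up to scale, the canonically balanced bases of Donaldson \cite{Don}; see \cite{BBGZ} for the variational point of view. Berman \cite{Berm} studied the positivity of balanced metrics in families with a relatively ample line bundle.

Lemma \ref{lem:identity}, and the choice of representatives in Theorem \ref{thm:negative}, adapt Berndtsson's curvature computation \cite[Section 4]{Bern09} to a first order deformation. His strict positivity theorems \cite{Bern11} treat a twisting line bundle that is trivial or positive along the fibers. Ours is only semipositive, and this is why Proposition \ref{prop:vertical} is needed. The proof of Theorem \ref{thm:precise} (2) combines the iteration of Berndtsson--P\u{a}un \cite{BP} with the use of optimal extension found in \cite{GZ,HPS}.

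For projective families, the relation between $\lambda_m$ and the birational variation of the fibers is due to Kawamata \cite{Kaw}. Tsuji \cite{Tsu} approached that relation through canonical measures.

\subsection{Structure of the paper}

Section \ref{sec:prelim} collects the results that we quote and proves Theorem \ref{thm:precise} (1). Section \ref{sec:psh} proves Theorem \ref{thm:precise} (2). Sections \ref{sec:vertical} and \ref{sec:identity} deal with first order deformations of a single manifold. Section \ref{sec:proofs} completes the proofs.

\section{Preliminaries}\label{sec:prelim}

\subsection*{Notations and conventions}
\begin{enumerate}[(i)]
\item $A^{0,q}(E)$ is the space of smooth $(0,q)$-forms with values in a holomorphic vector bundle $E$. Vector fields are of type $(1,0)$.
\item Repeated coordinate indices $j,k,l$ are summed. The index $i$ labels the entries of a tuple and is never summed implicitly. For tuples, we write $\langle\tau,\sigma\rangle=\sum_i\tau_i\overline{\sigma_i}$ in a local trivialization.
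\item Let $g$ be a K\"ahler metric. For a vector field $v$ and for $A\in A^{0,1}(T_X)$, we put
\[
v^\flat=g_{k\bar l}\,v^k\,d\bar z^l,\qquad A^\flat=g_{k\bar l}\,A^k_{\bar j}\,d\bar z^j\wedge d\bar z^l .
\]
The K\"ahler condition gives
\begin{equation}\label{eq:flat}
\db(v^\flat)=(\db v)^\flat .
\end{equation}
The same notation and formula apply to tensors with values in a holomorphic line bundle. If $\db A=0$, then $A^\flat$ represents the contraction of $[A]$ with the K\"ahler class, up to a nonzero constant.
\end{enumerate}

\subsection{K\"ahler spaces}

A function on a complex space is \emph{smooth}, \emph{plurisubharmonic} (psh), or \emph{smooth and strictly psh} if it is locally the restriction of such a function under a local embedding $z$ into some $\mathbb{C}^N$. A continuous function $\phi$ is \emph{strongly psh} if, locally, $\phi-\epsilon|z|^2$ is psh for some $\epsilon>0$. A function is \emph{pluriharmonic} if it is locally the real part of a holomorphic function. A complex space is \emph{K\"ahler} if it has an open cover carrying smooth strictly psh functions whose differences are pluriharmonic.

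\begin{thm}[{\cite[Theorem 5.3.1]{FN}}]\label{thm:FN}
A continuous function on a complex space is psh if and only if its pullback under every holomorphic map from a disc is subharmonic.
\end{thm}

\begin{thm}[{\cite[Theorem 1]{Var}}]\label{thm:Var}
Let $M$ be a second countable complex space. Suppose that an open cover of $M$ carries continuous strongly psh functions whose differences are pluriharmonic. Then $M$ is K\"ahler.
\end{thm}

\subsection{Polarized families and their moduli}

\begin{de}\label{de:family}
A \emph{polarized family} is a smooth proper morphism $\pi\colon\cX\to S$ with connected fibers, together with a section $\alpha$ of $R^2\pi_*\mathbb{R}$ that is a K\"ahler class on every fiber. We denote its Kodaira--Spencer map at $0\in S$ by $\rho_0\colon T_0S\to H^1(X_0,T_{X_0})$.
\end{de}

Since $S$ is reduced and $h^{0,2}(X_s)$ is locally constant, $R^2\pi_*\cO_{\cX}$ is locally free and commutes with base change. The image of $\alpha$ in this sheaf vanishes at every point, so it is zero. Restricting to first order deformations gives the standard relation
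\begin{equation}\label{eq:polarized}
\rho_0(v)\cup\alpha_0=0\quad\text{in }H^2(X_0,\cO_{X_0})\qquad(v\in T_0S).
\end{equation}

\begin{thm}[\cite{Fuj,Sch84}]\label{thm:moduli}
The set $\fM$ of isomorphism classes of non-uniruled polarized K\"ahler manifolds is a complex space. Every $(X,\alpha)\in\fM$ is the fiber over a point $0$ of a polarized family $\cX\to S$, where $S$ carries an action of a finite group $G$ fixing $0$, such that the following hold.
\begin{enumerate}[(a)]
\item The classifying map $p\colon S\to\fM$ identifies $S/G$ with an open subset of $\fM$.
\item Every element of $G$ is covered by an automorphism of $\cX$.
\item The map $\rho_0$ is injective.
\item For every $s\in S$, every germ of a polarized deformation of $(X_s,\alpha_s)$ is a pullback of the germ of $\cX$ at $s$.
\end{enumerate}
\end{thm}

Here $S$ is the locus in the Kuranishi space along which $\alpha$ remains of type $(1,1)$. We call $(S,G)$ a \emph{chart} centered at $(X,\alpha)$. It may be replaced by any $G$-invariant neighborhood of $0$.

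\begin{rem}\label{rem:countable}
Each connected component of $\fM$ is second countable. Indeed, the underlying smooth manifold together with the class $\alpha$ is constant along the component, up to diffeomorphism. The complex structures on that manifold for which $\alpha$ is K\"ahler form a second countable space in the $C^\infty$ topology. The non-uniruled ones map continuously to $\fM$ by Kuranishi's theorem. So the component is Lindel\"of, and hence second countable.
\end{rem}

\subsection{Extension of pluricanonical forms}

Let $\Delta\subset\mathbb{C}$ denote a disc centered at $0$. We write $\operatorname{av}_\Delta$ for the average over $\Delta$ with respect to area.

\begin{thm}[\cite{Lev}]\label{thm:Levine}
Let $\cX\to\Delta$ be a smooth proper family of K\"ahler manifolds. If a general section of $K^m_{X_0}$ has a smooth, possibly empty, divisor, then $h^0(X_t,K_{X_t}^m)$ is constant near $t=0$.
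\end{thm}

\begin{thm}[\cite{Cao}]\label{thm:OT}
Let $\cX\to\Delta$ be a smooth proper morphism from a K\"ahler manifold. Let $(L,h)$ be a line bundle on $\cX$ with a singular Hermitian metric of semipositive curvature, which is not identically infinite on $X_0$. Then every $u\in H^0(X_0,K_{X_0}\otimes L)$ with $\int_{X_0}|u|_h^2<\infty$ extends to $U\in H^0(\cX,\omega_{\cX/\Delta}\otimes L)$ such that
\[
\operatorname{av}_{\Delta}\int_{X_t}|U|^2_h\le\int_{X_0}|u|_h^2 .
\]
\end{thm}

The next two lemmas are standard.

\begin{lem}\label{lem:total}
The total space of a polarized family over $\Delta$ is K\"ahler after $\Delta$ is shrunk.
\end{lem}

\begin{proof}
We regard $\alpha$ as a class in $H^2(\cX,\mathbb{R})$. Its image in $H^2(\cX,\cO_{\cX})=H^0(\Delta,R^2\pi_*\cO_{\cX})$ is zero, so it is represented by a closed real $(1,1)$-form. By the $\partial\db$-lemma on $X_0$, we can add $\sqrt{-1}\partial\db$ of a function to make this form positive on $X_0$. After adding a large multiple of $\sqrt{-1}\,dt\wedge d\bar t$, it is positive near $X_0$.
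\end{proof}

\begin{lem}\label{lem:plurigenera}
Let $\pi\colon\cX\to S$ be a polarized family. For every $l\ge1$, the set of $s\in S$ for which $K^l_{X_s}$ is globally generated is open. If all fibers have semiample canonical bundle, then $\pi_*\omega^m_{\cX/S}$ is locally free and commutes with base change for every $m\ge2$.
\end{lem}

\begin{proof}
Suppose that $K^l_{X_0}$ is globally generated. The set where $h^0(K^l_{X_s})\ge h^0(K^l_{X_0})$ is analytic. By Bertini's theorem and Theorem \ref{thm:Levine}, it contains the germ of every disc through $0$, so it is a neighborhood of $0$. By semicontinuity, $h^0(K^l_{X_s})$ is then constant near $0$. Grauert's base change theorem shows that all sections of $K^l_{X_0}$ extend, and the extensions generate $\omega^l_{\cX/S}$ near $X_0$.

For the second assertion, it suffices to show that $h^0(K^m_{X_s})$ is locally constant along discs, since any two points of a connected complex space are joined by a chain of discs. Over a small disc, the total space is K\"ahler, and $\omega^{m-1}_{\cX/\Delta}$ has a smooth semipositive metric by the first paragraph. Theorem \ref{thm:OT} extends all sections of $K_{X_0}^m$. Together with semicontinuity, this gives the claim.
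\end{proof}

This proves Theorem \ref{thm:precise} (1) and the openness of $\fM^{\sa}$.

\subsection{Beltrami differentials over a singular base}

We need the usual description of a family by Beltrami differentials that depend holomorphically on the parameter. We include a proof because the base is singular.

\begin{lem}\label{lem:beltrami}
Let $\pi\colon\cX\to S$ be smooth and proper, let $0\in S$, and put $X=X_0$. Let $u=(u_1,\dots,u_r)$ be sections of $\omega^m_{\cX/S}$. After shrinking $S$, embed it in a ball $B$ centered at $0$ with $T_0B=T_0S$. Then there exist
\[
\varphi(s)\in A^{0,1}(T_X),\qquad \sigma(s)=(\sigma_1(s),\dots,\sigma_r(s))\in A^{0,0}(K_X^m)^{\oplus r}\qquad(s\in B),
\]
smooth on $X\times B$ and holomorphic in $s$, such that $\varphi(0)=0$, $\sigma(0)=u|_X$, and the following hold.
\begin{enumerate}
\item For $s\in S$ and every $r\times r$ matrix $c$,
\[
I(c\,u|_{X_s})=\int_X|c\,\sigma(s)|^{2/m}\det\bigl(1-\varphi(s)\overline{\varphi(s)}\bigr).
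\]
\item For $v\in T_0S$, let $A$ and $\tau$ be the derivatives of $\varphi$ and $\sigma$ along $v$. Then $\db A=0$, $[A]=\pm\rho_0(v)$, and
\begin{equation}\label{eq:firstorder}
\partial_{\bar l}\tau=A^k_{\bar l}\,\partial_k\sigma+m\,(\partial_kA^k_{\bar l})\,\sigma,
\end{equation}
where $\sigma=\sigma(0)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\overline X$ be the conjugate manifold. The diagonal of $X\times\overline X$ has a Stein neighborhood $W$ by \cite{Gra58}, and $W$ has a Stein neighborhood in $\cX\times\overline X$ by \cite{Siu}. We embed $W$ in some $\mathbb{C}^N$, extend the embedding to a holomorphic map on this neighborhood, and compose it with a holomorphic tubular retraction. This gives a holomorphic retraction $R$ onto $W$ from a neighborhood of $W$ in $\cX\times\overline X$.

The map $(R,\pi)$ is a morphism of smooth $S$-spaces that is the identity over $0$. It is therefore an isomorphism near the diagonal. For $s$ near $0$, let $\Theta_s(x)\in X_s$ be the $\cX$-component of $(R,\pi)^{-1}((x,\bar x),s)$. Then $\Theta_s\colon X\to X_s$ is a diffeomorphism and $\Theta_0=\mathrm{id}$.

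Let $\zeta^1,\dots,\zeta^n$ be relative local coordinates on $\cX$ that restrict to $z^1,\dots,z^n$ on $X$. Via $\Theta$, they become convergent power series in $(z,\bar z,s)$. Write $u_i=h_i(\zeta,s)(d\zeta^1\wedge\dots\wedge d\zeta^n)^m$, and define $\varphi$ and $\sigma$ by
\[
\partial_{\bar l}\zeta^k=\varphi^j_{\bar l}\,\partial_j\zeta^k,\qquad \sigma_i=h_i(\zeta,s)\det(\partial_j\zeta^k)^m .
\]
They do not depend on the choice of $\zeta$, and they are tensorial in $z$. We extend them from $S$ to $B$ locally on $X$, and patch the extensions by a partition of unity on $X$. Since $d\zeta^k=\partial_j\zeta^k\,(dz^j+\varphi^j_{\bar l}\,d\bar z^l)$, assertion (1) is the change of variables formula.

The vector $v$ is a derivation of $\cO_{S,0}$, so we may apply it to the defining formulas. Let $\chi^k$ be the derivative of $\zeta^k$ along $v$. Then $A^k_{\bar l}=\partial_{\bar l}\chi^k$, which is the Dolbeault description of the Kodaira--Spencer class. Moreover, $\tau_i-\chi^k\partial_k\sigma_i-m(\partial_k\chi^k)\sigma_i$ is holomorphic. Applying $\partial_{\bar l}$ gives \eqref{eq:firstorder}.
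\end{proof}

\section{Plurisubharmonicity of the determinant norm}\label{sec:psh}

In this section, $|mK_{X_s}|$ may have base points.

\begin{proof}[Proof of Theorem \ref{thm:precise} (2)]
Take a local frame $u$ of $\pi_*\omega^m_{\cX/S}$ with $u_1\wedge\dots\wedge u_r=e$. By Lemma \ref{lem:beltrami}, $I(c\,u|_{X_s})$ is continuous in $(s,c)$. It is positive for $c\ne0$ and homogeneous of degree $2/m$ in $c$. Locally in $s$, it is thus bounded below by a positive multiple of $|c|^{2/m}$. Hence its infimum over $c\in SL_r(\mathbb{C})$ is attained, positive, and continuous in $s$. This shows that $\Psi$ is continuous.

By Theorem \ref{thm:FN} and base change, it remains to prove $\Psi(0)\le\operatorname{av}_\Delta\Psi$ when $S$ is a disc and $\Delta\Subset S$ is small. By Lemma \ref{lem:total}, we may assume that $\cX$ is K\"ahler. Let $\sigma$ be a basis of $H^0(X_0,K^m_{X_0})$ that computes $\|e(0)\|_m$. We put
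\[
C:=\inf_U\ \operatorname{av}_\Delta I(U|_{X_t})<\infty,
\]
where $U$ runs over the $r$-tuples of sections of $\omega^m_{\cX/S}$ on $\pi^{-1}(\Delta)$ that extend $\sigma$.

We claim that $C\le I(\sigma)$. Each such $U$ defines a semipositive singular metric $h=|U|^{-2(m-1)/m}$ on $\omega^{m-1}_{\cX/S}$, and $\sum_i\int_{X_0}|\sigma_i|_h^2=I(\sigma)$. Applying Theorem \ref{thm:OT} to every $\sigma_i$, we obtain an extension $U'$ with
\[
\operatorname{av}_\Delta\int_{X_t}|U'|^2\,|U|^{-2(m-1)/m}\le I(\sigma).
\]
H\"older's inequality gives
\[
C\le\operatorname{av}_\Delta I(U'|_{X_t})\le I(\sigma)^{1/m}\bigl(\operatorname{av}_\Delta I(U|_{X_t})\bigr)^{(m-1)/m}.
\]
Taking the infimum over $U$ proves the claim.

For any extension $U$, write $U_1\wedge\dots\wedge U_r=\delta\,e$. The function $\delta$ is holomorphic and $\delta(0)=1$. By Definition \ref{de:norm},
\[
\Psi(t)\ge\log|\delta(t)|^2-mr\log I(U|_{X_t}).
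\]
We average this over $\Delta$. Since $\log|\delta|^2$ is subharmonic and $\log$ is concave, we get $\operatorname{av}_\Delta\Psi\ge-mr\log\operatorname{av}_\Delta I(U|_{X_t})$. By the claim, it follows that $\operatorname{av}_\Delta\Psi\ge-mr\log I(\sigma)=\Psi(0)$.
\end{proof}

\section{Vertical vector fields on the Iitaka fibration}\label{sec:vertical}

We fix the following data in this section and the next.

\begin{setup}\label{setup}
Let $(X,g)$ be a compact K\"ahler manifold, and let $m\ge2$ be such that $K_X^m$ is globally generated. Let $\sigma=(\sigma_1,\dots,\sigma_r)$ be a basis of $H^0(X,K_X^m)$, and let $\Phi\colon X\to\mathbb{P}^{r-1}$ be the morphism that it defines. We put $X_i:=\{\sigma_i\ne0\}$.
\end{setup}

A deformation that is trivial on each $X_i$, compatibly with $\Phi$, need not be trivial.

\begin{ex}\label{ex:bundle}
Let $C$ be a curve of genus at least two and let $E$ be an elliptic curve. The space $H^1(C,\cO_C)$ parameterizes principal $E$-bundles over $C$ that deform $C\times E$. Their pluricanonical forms are identified with those of $C$, and $I$ is a fixed multiple of the corresponding integral on $C$. So $\Psi$ is constant along this nontrivial family.
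\end{ex}

This cannot happen for a deformation that preserves a K\"ahler class.

\begin{prop}\label{prop:vertical}
In Setup \ref{setup}, let $A\in A^{0,1}(T_X)$ satisfy $A^\flat=0$. Suppose that there are smooth vector fields $v_i$ on $X_i$ such that $\db v_i=-A$ on $X_i$ and $d\Phi(v_i-v_{i'})=0$ on $X_i\cap X_{i'}$. Then $A$ is $\db$-exact on $X$.
\end{prop}

\begin{proof}
Let $f\colon X\to Y$ be the Stein factorization of $\Phi$. Then $X_i=f^{-1}(Y_i)$ for open subsets $Y_i\subset Y$. Choose a smooth dense Zariski open subset $Y^\circ\subset Y$ over which $f$ is smooth and on which $Y\to\mathbb{P}^{r-1}$ is an immersion. On $X^\circ:=f^{-1}(Y^\circ)$, the kernel of $d\Phi$ is $T_{X/Y}$.

\smallskip\noindent\emph{Step 1: correction over $Y^\circ$.}
Let $F$ be a fiber over $Y^\circ$. Then $K_F^m$ is trivial. The map
\[
H^0(F,T_F)\to H^1(F,\cO_F),\qquad \xi\mapsto[\xi^\flat],
\]
depends only on the K\"ahler class of $g|_F$. That class contains a Ricci-flat metric \cite{Yau}. For such a metric, holomorphic vector fields and harmonic $(0,1)$-forms are exactly the parallel ones, by Bochner's formula. So the map is bijective. Since $h^1(F,\cO_F)$ is constant on $Y^\circ$, Grauert's theorem shows that $\flat$ induces an isomorphism of vector bundles
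\begin{equation}\label{eq:iso}
f_*T_{X/Y}\xrightarrow{\ \sim\ }R^1f_*\cO_X\qquad\text{on }Y^\circ,
\end{equation}
compatible with restriction to the fibers.

By \eqref{eq:flat}, we have $\db(v_i^\flat)=-A^\flat=0$. Hence $v_i^\flat$ defines a holomorphic section of $R^1f_*\cO_X$ over $Y_i$. Let $\xi_i$ be the vertical holomorphic vector field on $X_i\cap X^\circ$ that corresponds to this section under \eqref{eq:iso}. The difference $(v_i-\xi_i)-(v_{i'}-\xi_{i'})$ is vertical and holomorphic, and its image under \eqref{eq:iso} is zero. So it vanishes. The fields $v_i-\xi_i$ therefore glue to a smooth vector field $w$ on $X^\circ$. We have $\db w=-A$, and $w^\flat|_F$ is $\db$-exact for every fiber $F$ over $Y^\circ$.

\smallskip\noindent\emph{Step 2: an estimate on each fiber.}
Let $F$ be a fiber over $Y_i\cap Y^\circ$. Choose a generator $s_F$ of $H^0(F,K_F^m)$ and put $d\mu_F=|s_F|^{2/m}$. The divergence of $\xi_i|_F$ with respect to $d\mu_F$ is locally $\partial_k\xi_i^k+\frac1m\xi_i^k\partial_k\log s_F$. It is holomorphic and has integral zero, so it vanishes. Writing $w^\flat|_F=\db\chi$, we obtain
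\[
\int_Fg(w,\overline{\xi_i})\,d\mu_F=\int_F\overline{\xi_i}(\chi)\,d\mu_F=0 .
\]
Since $v_i=w+\xi_i$, it follows that
\begin{equation}\label{eq:L2}
\int_F|\xi_i|_g^2\,d\mu_F\le\int_F|v_i|_g^2\,d\mu_F .
\end{equation}

\smallskip\noindent\emph{Step 3: extension.}
The measure $|\sigma_i|^{2/m}$ is a smooth positive volume form on all of $X_i$. If $y$ is a coordinate system on an open subset of $Y_i\cap Y^\circ$, then $\sigma_i/f^*(dy^1\wedge\dots\wedge dy^{\dim Y})^m$ restricts to a generator of $H^0(F,K_F^m)$ on every fiber. Hence \eqref{eq:L2} and Fubini's theorem give
\[
\int_{f^{-1}(V)\cap X^\circ}|\xi_i|_g^2\,|\sigma_i|^{2/m}\le\int_{f^{-1}(V)}|v_i|_g^2\,|\sigma_i|^{2/m}<\infty
\]
for every open $V\Subset Y_i$. A square integrable holomorphic function extends across a proper analytic subset. So $\xi_i$ extends holomorphically to $X_i$. Then $w=v_i-\xi_i$ extends smoothly to $X$, and $\db w=-A$.
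\end{proof}

\section{The second variation of the pluricanonical volume}\label{sec:identity}

We keep Setup \ref{setup}. In local coordinates, we put
\[
|\sigma|^2=e^{m\psi},\qquad d\mu=|\sigma|^{2/m}=e^\psi d\lambda,\qquad \nabla_k\sigma=\partial_k\sigma-m\psi_k\sigma ,
\]
where subscripts on $\psi$ denote derivatives. Then $\langle\nabla_k\sigma,\sigma\rangle=0$ and
\begin{equation}\label{eq:theta}
\theta(v):=\psi_{k\bar l}\,v^k\overline{v^l}=\frac{|\nabla_v\sigma|^2}{m|\sigma|^2}.
\end{equation}
In particular $\theta(v)\ge0$, with equality if and only if $d\Phi(v)=0$.

Let $A\in A^{0,1}(T_X)$ be $\db$-closed, and let $\tau$ be an $r$-tuple of smooth sections of $K_X^m$ that satisfies \eqref{eq:firstorder}. We put
\[
h:=\frac{\langle\tau,\sigma\rangle}{m|\sigma|^2},\qquad \tau^\perp:=\tau-mh\sigma,\qquad \gamma:=\tau^\perp+h\sigma=\tau-(m-1)h\sigma,
\]
so that $\langle\tau^\perp,\sigma\rangle=0$. We define
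\[
Q(A,\tau):=\int_X\Bigl(|h|^2+\frac{|\tau^\perp|^2}{m|\sigma|^2}-A^k_{\bar l}\,\overline{A^l_{\bar k}}\Bigr)d\mu .
\]
Suppose that $\sigma(t)=\sigma+t\tau+O(t^2)$ and $\varphi(t)=tA+O(t^2)$ are holomorphic in $t$. Expanding the integrand, and using $|\tau|^2=m^2|h|^2|\sigma|^2+|\tau^\perp|^2$, we find
\begin{equation}\label{eq:second}
\frac{\partial^2}{\partial t\,\partial\bar t}\Big|_{t=0}\int_X|\sigma(t)|^{2/m}\det\bigl(1-\varphi(t)\overline{\varphi(t)}\bigr)=Q(A,\tau).
\end{equation}

For a constant matrix $a$, the tuple $\tau+a\sigma$ also satisfies \eqref{eq:firstorder}. The aim of this section is the following.

\begin{thm}\label{thm:negative}
Suppose that $A^\flat$ is $\db$-exact and that $A$ is not $\db$-exact. Then there is an $r\times r$ matrix $a$ such that $Q(A,\tau+a\sigma)<0$.
\end{thm}

We need some more notation. Put $W=e^{-(m-1)\psi}$. For smooth sections $s,s'$ of $K_X^m$, and for $\eta,\eta'\in A^{0,1}(T_X\otimes K_X^m)$, we set
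\[
(s,s'):=\int_Xs\,\overline{s'}\,W\,d\lambda,\qquad q(\eta,\eta'):=\int_X\eta^k_{\bar l}\,\overline{\eta'^{\,l}_{\bar k}}\,W\,d\lambda .
\]
The Hermitian form $q$ is indefinite in general. However, if $\eta^\flat=0$, then $\eta^k_{\bar l}=\eta^l_{\bar k}$ in a unitary frame, and $q(\eta,\eta)$ is the squared $L^2$-norm of $\eta$.

For $\nu\in A^{0,0}(T_X\otimes K_X^m)$ and $\eta$ as above, we put
\[
D\nu:=W^{-1}\partial_k(W\nu^k),\qquad (D\eta)_{\bar l}:=W^{-1}\partial_k(W\eta^k_{\bar l}).
\]
These operators are globally defined. Indeed, $T_X\otimes K_X^m=\Omega_X^{n-1}\otimes K_X^{m-1}$, and up to sign $D$ is the $(1,0)$-part of the Chern connection of $(K_X^{m-1},W)$. Stokes' theorem gives
\begin{equation}\label{eq:parts}
(s,D\nu)=-\int_X\partial_{\bar l}s\,\overline{\nu^l}\,W\,d\lambda,\qquad q(\eta,\db\nu)=-\int_X(D\eta)_{\bar l}\,\overline{\nu^l}\,W\,d\lambda .
\end{equation}

\begin{lem}\label{lem:identity}
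Suppose that $\nu_1,\dots,\nu_r\in A^{0,0}(T_X\otimes K^m_X)$ satisfy $D\nu_i=-\gamma_i$. Put
\[
\eta_i:=\sigma_iA+\db\nu_i,\qquad v:=\frac{1}{|\sigma|^2}\sum_i\overline{\sigma_i}\,\nu_i .
\]
Then
\[
-Q(A,\tau)=\sum_iq(\eta_i,\eta_i)+(m-1)\int_X\Bigl(\frac{|\tau^\perp+\nabla_v\sigma|^2}{m|\sigma|^2}+\sum_i\frac{\theta(\nu_i-\sigma_iv)}{|\sigma|^2}\Bigr)d\mu .
\]
\end{lem}

\begin{proof}
We put
\[
\beta_{\bar l}:=\partial_kA^k_{\bar l}+\psi_kA^k_{\bar l},\qquad b_{\bar l}:=\frac{\langle\tau,\nabla_l\sigma\rangle}{m|\sigma|^2}=\frac{\langle\tau^\perp,\nabla_l\sigma\rangle}{m|\sigma|^2}.
\]
Equation \eqref{eq:firstorder} reads $\partial_{\bar l}\tau=A^k_{\bar l}\nabla_k\sigma+m\beta_{\bar l}\,\sigma$. Since $\partial_{\bar l}(\overline{\sigma_i}/|\sigma|^2)=\overline{\nabla_l\sigma_i}/|\sigma|^2$, we get $\partial_{\bar l}h=\beta_{\bar l}+b_{\bar l}$. On the other hand, $D(\sigma_iA)_{\bar l}=A^k_{\bar l}\nabla_k\sigma_i+\beta_{\bar l}\,\sigma_i$. These three formulas give
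\begin{equation}\label{eq:Dsigma}
D(\sigma_iA)_{\bar l}=\partial_{\bar l}\gamma_i+(m-1)\,b_{\bar l}\,\sigma_i .
\end{equation}
From the definition of $D$ and from $D\nu_i=-\gamma_i$, we also have
\begin{equation}\label{eq:Ddbar}
(D\db\nu_i)_{\bar l}=-\partial_{\bar l}\gamma_i+(m-1)\,\psi_{k\bar l}\,\nu_i^k .
\end{equation}
The first formula of \eqref{eq:parts} shows that $\int_X\partial_{\bar l}\gamma_i\,\overline{\nu_i^l}\,W\,d\lambda=(\gamma_i,\gamma_i)$. Inserting \eqref{eq:Dsigma} and \eqref{eq:Ddbar} into the second formula, we obtain
\begin{align*}
q(\sigma_iA,\db\nu_i)&=-(\gamma_i,\gamma_i)-(m-1)\int_Xb_{\bar l}\,\sigma_i\,\overline{\nu_i^l}\,W\,d\lambda,\\
q(\db\nu_i,\db\nu_i)&=(\gamma_i,\gamma_i)-(m-1)\int_X\theta(\nu_i)\,W\,d\lambda .
\end{align*}
We expand $q(\eta_i,\eta_i)$ and sum over $i$. Since $W\,d\lambda=|\sigma|^{-2}d\mu$ and $|\gamma|^2=|\tau^\perp|^2+|h|^2|\sigma|^2$, the result is
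\begin{align*}
\sum_iq(\eta_i,\eta_i)={}&\int_X\Bigl(A^k_{\bar l}\,\overline{A^l_{\bar k}}-|h|^2-\frac{|\tau^\perp|^2}{|\sigma|^2}\Bigr)d\mu\\
&-(m-1)\int_X\Bigl(2\operatorname{Re}(b_{\bar l}\overline{v^l})+\sum_i\frac{\theta(\nu_i)}{|\sigma|^2}\Bigr)d\mu .
\end{align*}
Comparing with the definition of $Q$, we get
\[
-Q(A,\tau)=\sum_iq(\eta_i,\eta_i)+(m-1)\int_X\Bigl(\frac{|\tau^\perp|^2}{m|\sigma|^2}+2\operatorname{Re}(b_{\bar l}\overline{v^l})+\sum_i\frac{\theta(\nu_i)}{|\sigma|^2}\Bigr)d\mu .
\]
By the definition of $v$, we have $\sum_i\theta(\nu_i)=|\sigma|^2\theta(v)+\sum_i\theta(\nu_i-\sigma_iv)$. By \eqref{eq:theta},
\[
\frac{|\tau^\perp|^2}{m|\sigma|^2}+2\operatorname{Re}(b_{\bar l}\overline{v^l})+\theta(v)=\frac{|\tau^\perp+\nabla_v\sigma|^2}{m|\sigma|^2}.
\]
The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:negative}]
We first choose $a$. The map $\tau\mapsto\gamma$ is linear, and it is defined for all tuples of smooth sections of $K_X^m$. Pointwise, it is the identity on $\sigma^\perp$ and multiplication by $1/m$ on $\mathbb{C}\sigma$. Hence $(\tau,\tau')\mapsto\sum_i(\gamma_i,\tau'_i)$ is a positive definite Hermitian form. Choose $a$ so that $\tau+a\sigma$ is orthogonal, for this form, to the finite dimensional space $H^0(X,K_X^m)^{\oplus r}$. After replacing $\tau$ by $\tau+a\sigma$, every $\gamma_i$ is orthogonal to $H^0(X,K_X^m)$.

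Next we choose the $\nu_i$. Since $A^\flat$ is $\db$-exact, \eqref{eq:flat} gives a smooth vector field $v_0$ such that $A':=A+\db v_0$ satisfies $A'^\flat=0$. For a smooth section $s$ of $K_X^m$, define $\operatorname{grad}s\in A^{0,0}(T_X\otimes K_X^m)$ by $(\operatorname{grad}s)^\flat=\db s$. The operator $D\circ\operatorname{grad}$ is elliptic. By \eqref{eq:parts}, it is self-adjoint with kernel $H^0(X,K_X^m)$, and the image of $D$ is orthogonal to this kernel. So we can solve
\[
D(\operatorname{grad}s_i)=-\gamma_i-D(\sigma_iv_0).
\]
We put $\nu_i:=\sigma_iv_0+\operatorname{grad}s_i$. Then $D\nu_i=-\gamma_i$ and
\[
\eta_i=\sigma_iA'+\db\operatorname{grad}s_i,\qquad \eta_i^\flat=\sigma_iA'^\flat+\db\db s_i=0 .
\]
Thus every term on the right hand side of Lemma \ref{lem:identity} is nonnegative, and $Q(A,\tau)\le0$.

Suppose that $Q(A,\tau)=0$. Since $m\ge2$, we then have $\eta_i=0$ and $\theta(\nu_i-\sigma_iv)=0$ for all $i$. On $X_i$, put $v_i:=\nu_i/\sigma_i-v_0$. The first equation gives $\db v_i=-A'$. The second gives $d\Phi(v_i)=d\Phi(v-v_0)$, and the right hand side does not depend on $i$. By Proposition \ref{prop:vertical}, $A'$ is $\db$-exact. Then so is $A$, contrary to the assumption.
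\end{proof}

\section{Construction of the K\"ahler metric}\label{sec:proofs}

\subsection{Strict plurisubharmonicity}

\begin{proof}[Proof of Theorem \ref{thm:precise} (3)]
Put $X=X_0$ and fix a K\"ahler metric $g$ in the class $\alpha_0$. Choose a local frame $u$ of $\pi_*\omega^m_{\cX/S}$ such that $u_1\wedge\dots\wedge u_r=e$ and $u|_X$ computes $\|e(0)\|_m$. Let $B$, $\varphi(s)$ and $\sigma(s)$ be as in Lemma \ref{lem:beltrami}. We shrink $B$ so that, for every $s\in B$, the sections $\sigma_i(s)$ are linearly independent and have no common zero, and $\det(1-\varphi\overline\varphi)>0$. Then
\[
J(s,c):=\int_X|c\,\sigma(s)|^{2/m}\det\bigl(1-\varphi(s)\overline{\varphi(s)}\bigr)
\]
is a smooth function on $B\times GL_r(\mathbb{C})$. As in Section \ref{sec:psh}, it attains its minimum over $SL_r(\mathbb{C})$ for each $s$. The function
\[
\widetilde\Psi(s):=-mr\log\min_{c\in SL_r(\mathbb{C})}J(s,c)
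\]
on $B$ restricts to $\Psi$ on $S$.

We show that $\widetilde\Psi$ is smooth. The function $J(s,\cdot)$ descends to the symmetric space $SU(r)\backslash SL_r(\mathbb{C})$. The nonconstant geodesics of this space are $x\mapsto\operatorname{diag}(e^{x\ell_i/2})\,c$, where the $\ell_i$ are real, have sum zero, and are not all zero. Along such a geodesic, the integrand of $J$ is a positive multiple of $e^{\chi(x)}$, where
\[
\chi(x)=\frac1m\log\sum_ie^{x\ell_i}\bigl|(c\,\sigma(s))_i\bigr|^2 .
\]
Let $p_i$ be the $i$-th term of this sum divided by the whole sum. Then
\[
\chi''+\chi'^2=\frac1m\Bigl(\sum_ip_i\ell_i^2-\Bigl(\sum_ip_i\ell_i\Bigr)^2\Bigr)+\frac1{m^2}\Bigl(\sum_ip_i\ell_i\Bigr)^2\ge\frac1{m^2}\sum_ip_i\ell_i^2 .
\]
No $p_i$ vanishes identically on $X$. So $J(s,\cdot)$ has positive second derivative along every nonconstant geodesic. Its minimum is therefore its only critical point and is nondegenerate. By the implicit function theorem, $\widetilde\Psi$ is smooth.

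Now let $v\in T_0B=T_0S$ be nonzero, and let $A$ and $\tau$ be as in Lemma \ref{lem:beltrami} (2). The form $A^\flat$ is $\db$-exact by \eqref{eq:polarized}. The form $A$ is not $\db$-exact, because $\rho_0$ is injective. Take the matrix $a$ of Theorem \ref{thm:negative}, and put $j(t):=J(tv,e^{ta})$. By \eqref{eq:second},
\[
j_{t\bar t}(0)=Q(A,\tau+a\sigma)<0 .
\]
The matrix $e^{-t\operatorname{tr}(a)/r}e^{ta}$ lies in $SL_r(\mathbb{C})$. Hence
\[
\widetilde\Psi(tv)\ge2\operatorname{Re}(t\operatorname{tr}a)-mr\log j(t),
\]
with equality at $t=0$ by the choice of $u$. The difference of the two sides is smooth and has a minimum at $0$. Therefore
\[
\frac{\partial^2}{\partial t\,\partial\bar t}\Big|_{t=0}\widetilde\Psi(tv)\ge mr\Bigl(\frac{|j_t(0)|^2}{j(0)^2}-\frac{j_{t\bar t}(0)}{j(0)}\Bigr)>0 .
\]
So $\widetilde\Psi$ is strictly psh on a neighborhood of $0$ in $B$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:compact}]
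By Lemma \ref{lem:plurigenera} and compactness, $K^m_{X_s}$ is globally generated for all $s$ when $m$ is sufficiently divisible. By Theorem \ref{thm:precise} (3), $\lambda_m$ then has a metric with smooth strictly psh weights. Such a line bundle on a compact complex space is ample by \cite[\S3]{Gra62}.
\end{proof}

\subsection{Passage to the moduli space}

Let $(S,G)$ be a chart centered at a point of $\fM^{\sa}$. We shrink it so that it lies in a contractible Stein neighborhood of $0$ over which all fibers have semiample canonical bundle. Then every $\lambda_m$ has a generator $e_m$ on $S$. We put $\Psi_m:=-\log\|e_m\|_m^2$ if the $m$-th plurigenus is positive, and $\Psi_m:=0$ otherwise. We define a continuous function $\phi_m$ on $S/G\subset\fM^{\sa}$ by
\[
p^*\phi_m=\frac1{|G|}\sum_{g\in G}g^*\Psi_m .
\]

\begin{lem}\label{lem:descent}
For every $m\ge2$, the following hold.
\begin{enumerate}
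\item The functions $\phi_m$ and $\phi'_m$ of two charts differ by a pluriharmonic function on the overlap.
\item The function $\phi_m$ is psh.
\item The function $\phi_m$ is strongly psh near every point $(X,\alpha)$ for which $K_X^m$ is globally generated.
\end{enumerate}
\end{lem}

\begin{proof}
The norm $\|\cdot\|_m$ is preserved by isomorphisms of manifolds, and a change of generator adds a pluriharmonic function to the weight. By Theorem \ref{thm:moduli} (b), $p^*\phi_m-\Psi_m$ is therefore pluriharmonic.

(1) Let $s\in S$ and $s'\in S'$ have the same image in $\fM$. By Theorem \ref{thm:moduli} (d), the family over $(S,s)$ is the pullback of the family over $(S',s')$ under a map $\iota$, and $p=p'\circ\iota$. Then $\Psi_m-\iota^*\Psi'_m$ is pluriharmonic. Hence $p^*(\phi_m-\phi'_m)$ is the real part of a holomorphic function near $s$. Averaging that function over the stabilizer of $s$ in $G$, we obtain a holomorphic function near $p(s)$ with real part $\phi_m-\phi'_m$.

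(2) A continuous function on $S/G$ is psh if its pullback to $S$ is psh. This follows from Theorem \ref{thm:FN}, because every germ of a disc in $S/G$ lifts to $S$ after a base change $t\mapsto t^k$. Now apply Theorem \ref{thm:precise} (2).

(3) By (1), we may assume that the chart is centered at $(X,\alpha)$. By Theorem \ref{thm:moduli} (c) and Theorem \ref{thm:precise} (3), $p^*\phi_m$ is smooth and strictly psh near $0$. Let $z$ be a local embedding of $S/G$ at $p(0)$. For small $\epsilon>0$, the function $p^*(\phi_m-\epsilon|z|^2)$ is psh near $0$. As in (2), $\phi_m-\epsilon|z|^2$ is then psh near $p(0)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
It suffices to treat one connected component $M$ of $\fM^{\sa}$. By Remark \ref{rem:countable}, $M$ is covered by countably many charts $U_a=S_a/G_a$ as above. Let $\phi_{a,m}$ be the corresponding functions. We cover each $U_a\cap U_b$ by countably many simply connected open sets $V$. By Lemma \ref{lem:descent} (1), there are holomorphic functions $F_{a,b,V,m}$ on $V$ with
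\[
\phi_{a,m}-\phi_{b,m}=\operatorname{Re}F_{a,b,V,m}.
\]
There are countably many sets $U_a$ and $V$, and each is exhausted by countably many compact sets. By a diagonal argument, we can choose constants $c_m>0$ such that all the series
\[
\phi_a:=\sum_{m\ge2}c_m\phi_{a,m},\qquad F_{a,b,V}:=\sum_{m\ge2}c_mF_{a,b,V,m}
\]
converge uniformly on compact sets. Then $\phi_a$ is continuous, $F_{a,b,V}$ is holomorphic, and $\phi_a-\phi_b=\operatorname{Re}F_{a,b,V}$ on $V$.

Let $(X,\alpha)\in U_a$, and choose $m\ge2$ such that $K_X^m$ is globally generated. By Lemma \ref{lem:descent} (3), the term $c_m\phi_{a,m}$ is strongly psh near this point. The sum of the other terms is psh by Lemma \ref{lem:descent} (2) and Theorem \ref{thm:FN}. Hence $\phi_a$ is strongly psh on $U_a$, and $M$ is K\"ahler by Theorem \ref{thm:Var}.
\end{proof}

\begin{thebibliography}{BBGZ13}

\bibitem[Berm13]{Berm} R.~J.~Berman, Relative K\"ahler--Ricci flows and their quantization, Anal. PDE \textbf{6} (2013), 131--180.

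\bibitem[BBGZ13]{BBGZ} R.~J.~Berman, S.~Boucksom, V.~Guedj, A.~Zeriahi, A variational approach to complex Monge--Amp\`ere equations, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{117} (2013), 179--245.

\bibitem[Bern09]{Bern09} B.~Berndtsson, Curvature of vector bundles associated to holomorphic fibrations, Ann. of Math. \textbf{169} (2009), 531--560.

\bibitem[Bern11]{Bern11} B.~Berndtsson, Strict and non strict positivity of direct image bundles, Math. Z. \textbf{269} (2011), 1201--1218.

\bibitem[BP10]{BP} B.~Berndtsson, M.~P\u{a}un, Bergman kernels and subadjunction, arXiv:1002.4145.

\bibitem[Cao17]{Cao} J.~Cao, Ohsawa--Takegoshi extension theorem for compact K\"ahler manifolds and applications, in \emph{Complex and symplectic geometry}, Springer INdAM Ser. \textbf{21} (2017), 19--38.

\bibitem[DN18]{DN} R.~Dervan, P.~Naumann, Moduli of polarised manifolds via canonical K\"ahler metrics, arXiv:1810.02576.

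\bibitem[Don09]{Don} S.~K.~Donaldson, Some numerical results in complex differential geometry, Pure Appl. Math. Q. \textbf{5} (2009), 571--618.

\bibitem[FN80]{FN} J.~E.~Forn\ae ss, R.~Narasimhan, The Levi problem on complex spaces with singularities, Math. Ann. \textbf{248} (1980), 47--72.

\bibitem[Fuj84]{Fuj} A.~Fujiki, Coarse moduli space for polarized compact K\"ahler manifolds, Publ. Res. Inst. Math. Sci. \textbf{20} (1984), 977--1005.

\bibitem[FS90]{FS} A.~Fujiki, G.~Schumacher, The moduli space of extremal compact K\"ahler manifolds and generalized Weil--Petersson metrics, Publ. Res. Inst. Math. Sci. \textbf{26} (1990), 101--183.

\bibitem[Gra58]{Gra58} H.~Grauert, On Levi's problem and the imbedding of real-analytic manifolds, Ann. of Math. \textbf{68} (1958), 460--472.

\bibitem[Gra62]{Gra62} H.~Grauert, \"Uber Modifikationen und exzeptionelle analytische Mengen, Math. Ann. \textbf{146} (1962), 331--368.

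\bibitem[GZ15]{GZ} Q.~Guan, X.~Zhou, A solution of an $L^2$ extension problem with an optimal estimate and applications, Ann. of Math. \textbf{181} (2015), 1139--1208.

\bibitem[HPS18]{HPS} C.~Hacon, M.~Popa, C.~Schnell, Algebraic fiber spaces over abelian varieties: around a recent theorem by Cao and P\u{a}un, Contemp. Math. \textbf{712} (2018), 143--195.

\bibitem[JSS19]{JSS} W.~Jian, Y.~Shi, J.~Song, A remark on constant scalar curvature K\"ahler metrics on minimal models, Proc. Amer. Math. Soc. \textbf{147} (2019), 3507--3513.

\bibitem[Kaw85]{Kaw} Y.~Kawamata, Minimal models and the Kodaira dimension of algebraic fiber spaces, J. Reine Angew. Math. \textbf{363} (1985), 1--46.

\bibitem[Koi83]{Koi} N.~Koiso, Einstein metrics and complex structures, Invent. Math. \textbf{73} (1983), 71--106.

\bibitem[Lev83]{Lev} M.~Levine, Pluri-canonical divisors on K\"ahler manifolds, Invent. Math. \textbf{74} (1983), 293--303.

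\bibitem[NS68]{NS} M.~S.~Narasimhan, R.~R.~Simha, Manifolds with ample canonical class, Invent. Math. \textbf{5} (1968), 120--128.

\bibitem[Ros06]{Ros} J.~Ross, Unstable products of smooth curves, Invent. Math. \textbf{165} (2006), 153--162.

\bibitem[Sch84]{Sch84} G.~Schumacher, Moduli of polarized K\"ahler manifolds, Math. Ann. \textbf{269} (1984), 137--144.

\bibitem[Sch85]{Sch85} G.~Schumacher, On the geometry of moduli spaces, Manuscripta Math. \textbf{50} (1985), 229--267.

\bibitem[Siu76]{Siu} Y.-T.~Siu, Every Stein subvariety admits a Stein neighborhood, Invent. Math. \textbf{38} (1976), 89--100.

\bibitem[Tsu10]{Tsu} H.~Tsuji, Global generation of the direct images of relative pluricanonical systems, arXiv:1012.0884.

\bibitem[Var89]{Var} J.~Varouchas, K\"ahler spaces and proper open morphisms, Math. Ann. \textbf{283} (1989), 13--52.

\bibitem[Vie91]{Vie91} E.~Viehweg, Quasi-projective quotients by compact equivalence relations, Math. Ann. \textbf{289} (1991), 297--314.

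\bibitem[Vie95]{Vie95} E.~Viehweg, \emph{Quasi-projective moduli for polarized manifolds}, Ergeb. Math. Grenzgeb. (3) \textbf{30}, Springer, 1995.

\bibitem[Yau78]{Yau} S.-T.~Yau, On the Ricci curvature of a compact K\"ahler manifold and the complex Monge--Amp\`ere equation I, Comm. Pure Appl. Math. \textbf{31} (1978), 339--411.

\end{thebibliography}

\end{document}
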